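# Algorithmic recognition of quasipositive braids and equations in mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a finite system of equations and inequations with constants has a solution in the mapping class group of a given compact oriented surface. In particular, one can decide whether a braid lies in a given product of conjugacy classes, and whether it is quasipositive, for any number of strings and any algebraic length. The proof shortens a solution first in the curve graph of the surface and then in the curve graphs of smaller and smaller subsurfaces. Each step is reduced to twisted equations in a free group.

## Introduction

The braid group $\mathrm{Br}_n$ is the mapping class group of a disc with $n$ marked points. A braid $X$ is *quasipositive* when it factors into conjugates of the Artin generators $\sigma_1,\dots,\sigma_{n-1}$. The number of factors must equal the exponent sum $e(X)$, also called the algebraic length. Recognizing quasipositive braids is thus a case of the *class product problem*: given elements $X,c_1,\dots,c_k$ of a group $G$, decide whether $X\in c_1^G\cdots c_k^G$, where $c^G$ is the conjugacy class of $c$.

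Orevkov [21] solved this problem when $k=2$ and the $c_i$ are powers of standard generators. He also decided quasipositivity for $n=3$ [20], and for $n=4$, $e(X)=3$ [22]. A general solution was announced in the preprint [2], but Kegel and Ren [14] record the question as open in September 2026, with Orevkov's three results as the known cases. Here we remove all restrictions on $n$, $k$ and the classes, as a consequence of a theorem on arbitrary equations.

A *surface* $S$ is compact, connected and oriented, with a finite set of interior marked points. Elements of its mapping class group $\mathrm{Mod}(S)$ preserve the orientation, fix $\partial S$ pointwise, and may permute the marked points. A *system* is a finite set of conditions $w=1$ and $w\ne1$, where each $w$ is a word in unknowns, standard generators (twists and half-twists), and their inverses. Its *length* is the total length of these words.

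**Theorem 1.** *There is an algorithm which, given a surface $S$ and a system over $\mathrm{Mod}(S)$, decides whether the system has a solution. This remains true if one prescribes the permutation of the marked points induced by each unknown.*

In other words, the existential theory of $\mathrm{Mod}(S)$ with constants is decidable, uniformly in $S$. The algorithm is as follows.

- *Step 1.* If $S$ has boundary, cap it by marked discs and add commutation equations (end of §4).
- *Step 2.* Compute the bound of Corollary 4.2 for the word length of a shortest solution.
- *Step 3.* Test all tuples of words within this bound.

**Theorem 2.** (a) *The class product problem is decidable in all mapping class groups, in particular in $\mathrm{Br}_n$, and in the Artin groups of type $B_n$.*

(b) *There is an algorithm which, given $n$ and $X\in\mathrm{Br}_n$, decides whether $X$ is quasipositive.*

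**Corollary 3.** *One can decide* (a) *whether an oriented link in $S^3$ is quasipositive;* (b) *whether the contact structure supported by a given planar open book is Stein fillable.*

**Remarks.** (1). Equations were known to be decidable in free groups [16], hyperbolic groups [25, 10], right-angled Artin groups [11], and $\mathrm{Br}_3$ [4]. Our proof relies on the theorem of Dahmani and Guirardel [10] on twisted equations.

(2). Cylinders, slices, and the lifting of equations to a free group are ideas of Rips and Sela [25]. Cylinders in curve graphs were constructed by Dahmani and Fujiwara [9] and by Petyt, Spriano and Zalloum [23]. In §2 we give a short construction with computable constants.

(3). The control of inequations by local quasigeodesics follows Dahmani [8]. Lemma 2.4 is in the spirit of Tao's treatment of periodic classes [26], and Step 4 in §4 is a ping-pong argument like that of [5]. The main new ingredients are Proposition 3.1, which allows constants that are short only in a curve graph, and the descent of §4.

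(4). Unlike the algorithm of [21], ours is not practical, and we do not estimate its complexity. Our method also does not cover all Artin groups of spherical type, which [21] treats in the two-factor case.

In §1 we collect known facts. In §2 we construct canonical paths, and in §3 we use them to shorten a solution in one subsurface. Theorem 1 is proved in §4, and its consequences in §5.

## §1. Facts about curve graphs and free groups used in the proofs

Until the end of the proof of Corollary 4.2, $S$ is closed, of genus $g$, with $p$ marked points, and $\xi(S)=3g+p-3\ge1$. We put $G=\mathrm{Mod}(S)$.

**Convention 1.1.** A *constant* is a number computable from the topological type of $S$. A quantity is *bounded* if it does not exceed a constant. It is *bounded in terms of* some parameters if it does not exceed a computable function of $S$ and these parameters. We use finite lists of orbit representatives of subsurfaces and of curve systems with boundedly many crossings. Such lists, and words for the mapping classes involved, are computed by enumerating combinatorial types.

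**Definition 1.2.** In a connected graph put $(x|y)_v=\frac12(d(v,x)+d(v,y)-d(x,y))$. The graph is *$\delta$-hyperbolic* if $(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta$ for all vertices. An edge path with vertices $v_0,\dots,v_k$ is a *$\lambda$-path* if $d(v_i,v_j)\ge|i-j|/\lambda-\lambda$ for all $i,j$.

In a $\delta$-hyperbolic graph the following hold; see [6] and [27; 5.16].

**(H1)** Along a $\lambda$-path, the products $(v_i|v_k)_{v_j}$ with $i\le j\le k$ are bounded in terms of $\delta,\lambda$.

**(H2)** There are $\ell_0,\lambda'$, computable from $\delta,\lambda$, such that a path is a $\lambda'$-path whenever all its subpaths of length $\le\ell_0$ are $\lambda$-paths.

**(H3)** Let $\delta\ge1$ and $\varepsilon=1/(5\delta)$. Let $\rho_v(x,y)$ be the infimum of $\sum_{i=1}^k e^{-\varepsilon(x_{i-1}|x_i)_v}$ over all sequences $x=x_0,\dots,x_k=y$ with $k\ge1$. Then $\rho_v$ is symmetric, satisfies the triangle inequality, and
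$$\tfrac12e^{-\varepsilon(x|y)_v}\le\rho_v(x,y)\le e^{-\varepsilon(x|y)_v}.$$
This includes the case $x=y$.

**Definition 1.3.** Curves are simple, closed, essential, and taken up to isotopy. A *domain* is an isotopy class of connected subsurfaces $W\subseteq S$ with essential boundary, of one of two kinds:

- an annulus without marked points, said to have *level* $0$;
- a subsurface for which the surface $\hat W$, obtained by collapsing each boundary circle to a marked point, has $\xi(\hat W)\ge1$. Its *level* is $\xi(\hat W)$.

Let $G_W\subset G$ consist of the classes supported in $W$ which fix all marked points. Let $\mathcal C(W)$ be the curve graph of $\hat W$ (the Farey graph in level 1), or the annular graph of [19] in level $0$. Let $\pi_W$ be the subsurface projection [19]. A curve *cuts* $W$ if its projection is non-empty. For curves or sets of curves, $d_W(\alpha,\beta)$ is the diameter of $\pi_W(\alpha)\cup\pi_W(\beta)$. Two domains *overlap* if the boundary of each cuts the other.

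If $V\ne W$ and the level of $V$ is at most that of $W$, then either $\partial V$ cuts $W$, or $V$ and $W$ are disjoint. So distinct domains of the same level either overlap or are disjoint. In the latter case $G_V$ and $G_W$ commute.

Two curves at distance $\ge3$ fill the surface. Hence a curve at distance $\ge3$ from a component of $\partial W$ cuts $W$. A finite filling set of curves has finite stabilizer.

All curve graphs of positive level are $\delta$-hyperbolic for one integer $\delta\ge1$ [18, 13]. There is a universal $M\ge6\delta$ for which the following hold in $S$, and likewise in every $\hat U$.

**(P1)** The projection to $W$ of a set of disjoint curves has diameter $\le M$, and $d_W(\alpha,\beta)$ is bounded in terms of the intersection number $i(\alpha,\beta)$. Conversely, if $d_W(\alpha,\beta)\le l$ for all domains $W$ cut by both curves, then $i(\alpha,\beta)$ is bounded in terms of $l$. See [3], and [29, 30] for explicit bounds.

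**(P2)** [19, 31]. If all vertices of a geodesic from $\alpha$ to $\beta$ cut a proper domain $W$, then $d_W(\alpha,\beta)\le M$.

**(P3)** [1, 17]. If $V,W$ overlap and $\alpha$ cuts both, then $\min\{d_V(\alpha,\partial W),d_W(\alpha,\partial V)\}\le M$.

**(P4)** [19], [28; Lemma 4.1]. Any two curves $\alpha,\beta$ are joined by a *tight* geodesic. Tightness is preserved by reversal and by mapping classes. If a vertex $v$ of such a geodesic cuts a proper domain $W$ which is also cut by $\alpha$ and $\beta$, then $\min\{d_W(\alpha,v),d_W(v,\beta)\}\le M$.

**(P5)** [28; Theorem 1.5]. There is a constant $N_0$ such that any set of more than $N_0$ curves contains three whose pairwise distances $d_W$ exceed $4M$ for one and the same domain $W$, possibly the whole surface.

**(P6)** [19; §2.4]. Let $W$ be an annulus with Dehn twist $T$, and let $\alpha$ cut $W$. Then $d_W(\alpha,T^k\alpha)$ differs from $|k|$ by at most $M$. Every vertex of $\mathcal C(W)$ is within $M$ of some $\pi_W(T^k\alpha)$.

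**Definition 1.4.** Let $\Sigma$ consist of the standard generators of $G$ and their inverses. Choose one *standard* domain in each of the finitely many $G$-orbits. Fix a finite filling set of curves $\mu$ containing the boundaries of the standard domains. In the expression $d_W(\cdot,\cdot)$, an element $g\in G$ stands for $g\mu$.

For $m\ge-1$, let $|g|_m$ be the word length with respect to the union of $\Sigma$ and all $G_U$ with $U$ standard of level $\le m$. Thus $|g|_{-1}$ is the usual word length. The length $|g|_{\xi(S)}$ is bounded, because $[G:G_S]\le p!$.

**Lemma 1.5.** *There is a constant $C\ge1$ such that, for all $g\in G$:*

(a) *$d_W(g,gs)\le C$ for every domain $W$ and every $s\in\Sigma\cup\{1\}$.*

(b) *If $V,W$ overlap, then $\min\{d_V(g,\partial W),d_W(g,\partial V)\}\le C$.*

(c) *If $V\ne W$ are disjoint, the level of $V$ is at most that of $W$, and $h\in G_V$, then $d_W(g,hg)\le C$.*

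(d) *If $U$ is standard of level $m$ and $u\in G_U$, then $|u|_{m-1}\le C(d_U(1,u)+1)$.*

*Proof.* (a). This follows from (P1) and equivariance.

(b). Choose $\alpha\in g\mu$ cutting $V$. If $d_V(g,\partial W)$ is large, then $d_V(\alpha,\partial W)>M$. So $\alpha$ crosses $\partial W$, hence cuts $W$, and (P3) applies.

(c). If $W$ has positive level, then $h$ acts trivially on $\mathcal C(W)$. Otherwise both domains are annuli. Choose a curve $\alpha$ cutting $W$ and disjoint from $V$. Then $h$ fixes all the curves $T^k\alpha$ of (P6), so it moves every vertex of $\mathcal C(W)$ a bounded distance.

(d). (Compare [18].) For $m=0$ use (P6). For $m>0$, the group $G_U$ acts on the connected graph $\mathcal C(U)$ with finitely many orbits of edges. So $u$ is a product of $O(d_U(1,u)+1)$ factors, each lying in a fixed finite set or in the stabilizer of one of finitely many fixed curves $\alpha$.

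Such a stabilizer has a subgroup of index $\le2$ which is a product of commuting groups $G_V$. Here $V$ runs over the components of $U\setminus\alpha$ of positive level and the annuli around $\alpha$ and $\partial U$. Each $V$ has level $<m$ and is a fixed translate of a standard domain. Hence $|\cdot|_{m-1}$ is bounded on the stabilizer. ∎

We use the following case of [10; Theorem 4]. *Given a free basis, a finite group $\Phi$ of automorphisms permuting the basis elements and their inverses, and a finite system of equations $\phi_1(x_{i_1})^{\pm1}\cdots\phi_k(x_{i_k})^{\pm1}=1$ with $\phi_j\in\Phi$, one can decide whether there is a solution whose reduced words belong to prescribed regular languages.*

**Lemma 1.6.** *Let a finite group $\Phi$ act on a finite graph $\Theta$, let $\omega_1,\dots,\omega_\nu$ be reduced edge paths, and let $\ell\ge1$. There are reduced paths $\omega_i'$, of length bounded in terms of $\nu,\ell,|\Phi|$ and the size of $\Theta$, such that:*

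(a) *$\omega_i'$ has the same endpoints and the same set of subpaths of length $\le\ell$ as $\omega_i$. In particular, $\omega_i'=\omega_i$ if $\omega_i$ is shorter than $\ell$.*

(b) *Every null-homotopic loop which is a product of six paths $\phi\omega_i^{\pm1}$, $\phi\in\Phi$, remains null-homotopic when each $\omega_i$ is replaced by $\omega_i'$.*

*Proof.* Regard paths as elements of the free group on the edges of $\Theta$. Then (a) is a regular constraint and (b) is a system of twisted equations. This system has the solution $(\omega_i)$. For given values of the parameters there are only finitely many such systems, and they can be listed. Decide which of them are solvable, find a solution of each solvable one by search, and take the largest length that occurs. ∎

## §2. Canonical paths

In this section $U$ is a domain of positive level, $X=\mathcal C(U)$, and $\hat G=\mathrm{Mod}(\hat U)$. Curves and domains are taken in $\hat U$.

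**Proposition 2.1.** *There are a connected graph $Y$ with an action of $\hat G$, a vertex $y_0$, and a constant $\lambda\ge1$ such that:*

(a) *Vertex stabilizers are finite, the number of vertex orbits is bounded, and $Y$ is equivariantly quasi-isometric to $X$ with bounded constants.*

(b) *For every $E\subset\hat G$ with $|E|\le\nu$ there are reduced $\lambda$-paths $\gamma_a$ from $y_0$ to $ay_0$, $a\in E$, with the following property. Whenever $a,b,ab\in E$, the loop $\gamma_a\cdot a\gamma_b\cdot\gamma_{ab}^{-1}$ is freely homotopic in $Y$ to a loop of length bounded in terms of $\nu$.*

We begin with cylinders. Hyperbolicity gives
$$d(v,w)\le|d(x,v)-d(x,w)|+6\delta\quad\text{if }(x|y)_v\le2\delta\text{ and }(x|y)_w\le2\delta.\tag{1}$$

**Lemma 2.2.** *There is a constant $r_1$ with the following property. Given $\nu$ ordered triples of vertices of $X$, there is an equivariant family of finite sets $\mathrm{Cyl}(x,y)=\mathrm{Cyl}(y,x)\subset X$, indexed by all pairs of vertices, such that:*

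(a) *$(x|y)_v\le2\delta$ for all $v\in\mathrm{Cyl}(x,y)$.*

(b) *A sphere of integer radius $t$ about $x$ contains at most $N_0$ points of $\mathrm{Cyl}(x,y)$. It contains at least one if $r_1\le t\le d(x,y)-r_1$.*

(c) *For each given triple $(x,y,z)$, the sets $\mathrm{Cyl}(x,y)$ and $\mathrm{Cyl}(x,z)$ agree in the ball of radius $(y|z)_x-B$ about $x$. Here $B$ is bounded in terms of $\nu$.*

*Proof.* Put
$$\varphi_v(x,y)=\inf\{\rho_v(x,a)+\rho_v(y,b)\mid v\text{ lies on a tight geodesic from }a\text{ to }b\}.$$
This function is invariant and symmetric in $x,y$. It satisfies $|\varphi_v(x,y)-\varphi_v(x,z)|\le\rho_v(y,z)$. Let $r_0=12\delta+4$ and $\theta_0=\frac14e^{-\varepsilon r_0}$. For $\theta\in[\theta_0,2\theta_0]$ put
$$\mathrm{Cyl}_\theta(x,y)=\{v\mid\varphi_v(x,y)<\theta\}.$$
We show that (a) and (b) hold for every $\theta$, and (c) for some $\theta$.

(a). If $v\in\mathrm{Cyl}_\theta(x,y)$, then by (H3) it lies on a tight geodesic from some $a$ to some $b$ with
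$$(x|a)_v>r_0,\qquad(y|b)_v>r_0.\tag{2}$$
Since $0=(a|b)_v\ge\min\{(a|x)_v,(x|y)_v,(y|b)_v\}-2\delta$, we get (a).

(b). Choose $r_1$ with $2e^{-\varepsilon r_1}<\theta_0$. Taking $a=x$ and $b=y$, we see that the cylinder contains all vertices of a tight geodesic from $x$ to $y$ at distance $\ge r_1$ from both ends.

Suppose a sphere about $x$ contains more than $N_0$ points of the cylinder. By (1), they are pairwise at distance $\le6\delta$. So (P5) gives three of them, $v_1,v_2,v_3$, and a proper domain $W$ with $d_W(v_i,v_j)>4M$ for $i\ne j$. By (P2), $\partial W$ is within $12\delta+1$ of each $v_i$.

Take $a,b$ as in (2) for $v=v_i$. Geodesics $[x,a]$ and $[y,b]$ stay at distance $>r_0$ from $v_i$, so all their vertices cut $W$. By (P2) and (P4), either $d_W(v_i,x)\le2M$ or $d_W(v_i,y)\le2M$. Two of the three points satisfy the same alternative, which is a contradiction.

(c). Fix a triple and a vertex $v$. We have $(y|z)_v\ge(y|z)_x-d(x,v)$. So the set of $\theta$ for which $v$ lies in exactly one of $\mathrm{Cyl}_\theta(x,y)$ and $\mathrm{Cyl}_\theta(x,z)$ has measure at most $e^{-\varepsilon((y|z)_x-d(x,v))}$.

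Only vertices of the two cylinders with $\theta=2\theta_0$ matter, and each sphere about $x$ contains at most $2N_0$ of them. Hence the set of $\theta$ violating (c) has measure at most $2\nu N_0e^{-\varepsilon B}/(1-e^{-\varepsilon})$. Choose $B$ making this less than $\theta_0$. ∎

Put $D=12\delta$.

**Lemma 2.3.** *The sets $\mathrm{Cyl}(x,y)$ can be partitioned equivariantly into sequences of non-empty slices $Q_1,\dots,Q_k$ of diameter $\le D$ such that:*

(a) *Exchanging $x$ and $y$ reverses the sequence.*

(b) *Consecutive terms of $x,Q_1,\dots,Q_k,y$ are at bounded distance. If $v\in Q_i$, $w\in Q_j$ and $i\le j$, then $d(x,w)-d(x,v)\ge(j-i)/N_0-2D-1$.*

(c) *For each given triple $(x,y,z)$, if $Q_i$ meets the ball of radius $(y|z)_x-B-2D$ about $x$, then $Q_1,\dots,Q_i$ are also the first $i$ slices of $\mathrm{Cyl}(x,z)$.*

*Proof.* Let $t(v)=d(x,v)$. For points of the cylinder write $v\prec w$ if $d(v,w)>D$ and $t(v)<t(w)$. By (1), this implies $t(w)-t(v)>6\delta$, so $\prec$ is transitive. Put
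$$\eta(v)=\#\{u\mid u\prec v\}-\#\{u\mid v\prec u\}.$$
Then $v\prec w$ implies $\eta(v)<\eta(w)$. The slices are the non-empty level sets of $\eta$, in increasing order. Their diameter is at most $D$.

(a). We have $0\le d(y,v)+t(v)-d(x,y)\le4\delta$. So exchanging $x$ and $y$ reverses $\prec$.

(b). Suppose the values of $t$ on two consecutive terms differed by more than a suitable constant. Then Lemma 2.2(b) would give a point of the cylinder whose slice lies strictly between them, which is impossible. Now (1) gives the first assertion. On $Q_i\cup\dots\cup Q_j$ we have $t(v)-D\le t\le t(w)+D$, so the second assertion also follows from Lemma 2.2(b).

(c). Let $r=(y|z)_x-B$. A point $u$ with $t(u)\le r-D$ precedes every point of either cylinder with $t>r$. So on such points the two functions $\eta$ differ by a constant. Let $v\in Q_i$ with $t(v)\le r-2D$. In either cylinder, $\eta(u)\le\eta(v)$ implies $t(u)\le r-D$. Hence the slices up to that of $v$ coincide. ∎

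Next we replace slices by objects that have finite stabilizers and finitely many orbits.

**Lemma 2.4.** *There is a constant $D_1\ge3$ with the following property. Let a finite group $H\subset\hat G$ preserve each of two non-empty sets $Q,Q'\subset X$ of diameter $\le D$, at distance $\ge D_1$ from each other. Let $\alpha\in Q$ and $\beta\in Q'$. Then there is a curve $\gamma$, within distance $1$ of a geodesic $[\alpha,\beta]$, such that $i(\gamma,h\gamma)$ is bounded for all $h\in H$.*

*Proof.* Call a proper domain $W$ *remote* if $\partial W$ is at distance $\ge D+3$ from $Q\cup Q'$. This condition is $H$-invariant. By (P2), the projections of $Q$ and of $Q'$ to a remote domain each have diameter $\le M$.

*Case 1. Some remote $W$ has $d_W(Q,Q')>10M$.* Let $\gamma$ be a component of $\partial W$. By (P2), it is within $1$ of $[\alpha,\beta]$. We show that $W$ overlaps no $hW$, which gives $i(\gamma,h\gamma)=0$.

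Suppose that $W$ overlaps $hW$, and write $W_j=h^jW$. By (P3), either $d_W(\beta,\partial W_1)\le M$ or $d_W(h^{-1}\beta,\partial W_{-1})\le M$. Replacing $h$ by $h^{-1}$ if necessary, we get $d_W(Q',\partial W_1)\le2M$. Then $d_W(\alpha,\partial W_1)>M$. So (P3) gives $d_{W_1}(\alpha,\partial W)\le M$, whence $d_W(Q,\partial W_{-1})\le2M$. Therefore
$$d_W(\partial W_{-1},\partial W_1)>6M.$$

Let $\gamma_1$ be a component of $\partial W_1$ cutting $W$, and put $\gamma_{j+1}=h\gamma_j$. We claim that every $\gamma_j$ cuts $W$ and satisfies $d_W(\gamma_j,\partial W_1)\le M$. This holds for $j=1$. If it holds for $j$, then $d_W(\gamma_j,\partial W_{-1})>M$. So $\gamma_j$ cuts $W_{-1}$, and $d_{W_{-1}}(\gamma_j,\partial W)\le M$ by (P3). Applying $h$ gives the claim for $j+1$. But when $j$ is the order of $h$, the curve $\gamma_j$ lies in $\partial W$ and does not cut $W$. This is a contradiction.

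*Case 2. Every remote $W$ has $d_W(Q,Q')\le10M$.* Let $\gamma$ be a middle vertex of a tight geodesic from $\alpha$ to $\beta$. By hyperbolicity, $d(\gamma,h\gamma)$ is bounded in terms of $\delta$ alone. Choose $D_1$ so large that geodesics $[\gamma,h\gamma]$ are at distance $\ge D+6$ from $Q\cup Q'$.

Let $W$ be a proper domain cut by $\gamma$ and $h\gamma$. If $W$ is not remote, then $d_W(\gamma,h\gamma)\le M$ by (P2). If $W$ is remote, then by (P4) both curves project within $M$ of $\pi_W(Q\cup Q')$, so $d_W(\gamma,h\gamma)\le12M$. Now (P1) bounds $i(\gamma,h\gamma)$. ∎

For a constant $N_1$, call a filling set of at most $N_1$ curves with pairwise intersection numbers $\le N_1$ a *frame*.

**Lemma 2.5.** *One can choose $N_1$ so that every curve belongs to a frame and, in Lemma 2.4, $\gamma$ belongs to an $H$-invariant frame.*

*Proof.* By [15], $H$ acts by isometries of a hyperbolic metric with cusps at the marked points. Its order is bounded by the Hurwitz bound. The geodesics representing $H\gamma$ project to a graph of bounded size in the quotient orbifold. Extend this graph to a triangulation of bounded size having the cone points and cusps among its vertices, and lift it.

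Thus, up to homeomorphism, $(H,\gamma)$ belongs to a finite computable list of simplicial actions with an edge loop. For each member of the list, choose a finite filling set containing $\gamma$ and take its $H$-orbit. Choose $N_1$ so that all these sets are frames. The case $H=1$ gives the first assertion. ∎

*Proof of Proposition 2.1.* The vertices of $Y$ are the frames. They have finite stabilizers, boundedly many orbits, and bounded diameter in $X$. Fix a frame $y_0$ and a curve $o\in y_0$.

Let $(Q,Q')$ be an ordered pair of non-empty finite sets of diameter $\le D$ at distance $\ge D_1$. Its stabilizer is finite. By Lemmas 2.4 and 2.5, this stabilizer fixes a frame $y(Q,Q')$ within bounded distance of a geodesic from $Q$ to $Q'$. Making the choice on orbit representatives, we obtain an equivariant map $y(\cdot,\cdot)$.

Given $E$, apply Lemmas 2.2 and 2.3 to all orderings of the triples $(o,ao,abo)$ with $a,b,ab\in E$. By Lemma 2.3(b), there is a constant $r$ such that $Q_i$ and $Q_{i+r}$ are always at distance $\ge D_1$. For $g,g'\in\hat G$, let $Q_1,\dots,Q_k$ be the slices of $\mathrm{Cyl}(go,g'o)$, and form the sequence
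$$gy_0,\ \ y(Q_1,Q_{1+r}),\ y(Q_{1+r},Q_1),\ \dots,\ y(Q_{k-r},Q_k),\ y(Q_k,Q_{k-r}),\ \ g'y_0.\tag{3}$$
If $k\le r$, only the two end terms are present. This sequence is equivariant, and exchanging $g$ and $g'$ reverses it. By Lemma 2.3(b), it is a quasigeodesic in $X$ with bounded steps, and its constants do not depend on $E$.

Join two distinct frames by an edge if their union has diameter at most $R_1$ in $X$. Choose the constant $R_1$ so large that consecutive terms of (3) are equal or adjacent, and so are any two frames containing equal or adjacent curves. Then (a) holds.

Let $\gamma_a$ be the sequence (3) for $(g,g')=(1,a)$, with repetitions and backtracking removed. Its vertices form a subsequence of (3), so it is a $\lambda$-path for a constant $\lambda$.

Consider a side $xy$ of a triangle $(o,ao,abo)$, with third vertex $z$. We have $(y|z)_x+(x|z)_y=d(x,y)$. So, by Lemma 2.3(c), a slice of this side is shared with another side, together with all slices between it and the common endpoint, unless its distance from $x$ is within $B+2D+4\delta$ of $(y|z)_x$. The number of exceptional slices is bounded in terms of $\nu$. Hence the three sequences (3) cancel in pairs at the corners, except for a number of terms bounded in terms of $\nu$. This proves (b). ∎

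## §3. Shortening in one domain

Let $U$ be a standard domain and $A\subset G$ its stabilizer. For $a\in A$ put $\|a\|=d_U(1,a)$. This function is symmetric and subadditive.

**Proposition 3.1.** *Let $E\subset A$ with $|E|\le\nu$, and let $R\ge1$. There is a map $f:E\to A$ such that:*

(a) *$f(a)\in G_Ua$;*

(b) *$f(ab)=f(a)f(b)$ whenever $a,b,ab\in E$;*

(c) *$f(a)=a$ if $\|a\|\le R$, and $\|f(a)\|>R$ if $\|a\|>R$;*

(d) *$\|f(a)\|$ is bounded in terms of $\nu$ and $R$.*

*Proof for an annulus.* The twist $T$ about $U$ is central in $A$. By (P6), we can write $a=T^{k(a)}c(a)$ with $\|c(a)\|$ bounded. Then $\|T^jc(a)\|$ differs from $|j|$ by at most a constant $C_1$, for every $j$. The integers $k(a)+k(b)-k(ab)$ are bounded.

Consider the following conditions on integers $k'(a)$:

- $k'(a)+k'(b)-k'(ab)=k(a)+k(b)-k(ab)$ whenever $a,b,ab\in E$;
- $k'(a)=k(a)$ if $|k(a)|\le R+C_1$, and $|k'(a)|>R+C_1$ otherwise.

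They have the solution $k'=k$. For given $\nu,R$ there are finitely many such linear systems, and their solvability is decidable. So there is a solution bounded in terms of $\nu,R$. Put $f(a)=T^{k'(a)}c(a)$. ∎

In the rest of the section $U$ has positive level. The group $A$ acts on the graph $Y$ of Proposition 2.1 through the restriction homomorphism $A\to\hat G$. Let $K$ be its kernel. Elements of $K$ can be represented by maps supported outside $U$, so $K$ commutes with $G_U$. The group $Z=K\cap G_U$ is free abelian of bounded rank, generated by the twists about $\partial U$. The image of $G_U$ has bounded index in $\hat G$. See [12; Ch. 3] for these facts.

Let $\mathcal T$ be the universal covering tree of $Y$, with a vertex $\tilde y_0$ over $y_0$. Let $\tilde A$ be the group of pairs consisting of an element of $A$ and a lift of its action to $\mathcal T$. The kernel $\Pi$ of $\tilde A\to A$ is the deck group. We identify $K$ with the normal subgroup of pairs $(k,\mathrm{id})$, $k\in K$.

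**Lemma 3.2.** *There is a normal subgroup $F$ of $\tilde A$ which maps into $G_U$, acts freely and without inversions on $\mathcal T$, and is such that $[\tilde A:FK]$ is bounded.*

*Proof.* The kernel of the action of $\hat G$ on the first homology mod $3$ of the punctured surface is normal, torsion-free, and of bounded index. Let $N$ be its preimage in $G_U$, and $\tilde N$ the preimage of $N$ in $\tilde A$. Then $\tilde N$ is normal in $\tilde A$, commutes with $K$, and meets $K$ in $Z$. The index $k=[\tilde A:\tilde NK]$ is bounded.

Stabilizers of vertices and edges of $Y$ in $\hat G$ are finite. So $\tilde N/Z$ acts freely and without inversions on $\mathcal T$, and is a free group. As $Z$ is central in $\tilde N$, there is a retraction $r:\tilde N\to Z$.

The group $\tilde A$ acts on $\mathrm{Hom}(\tilde N,Z)$ by conjugation on both sides, and $\tilde NK$ acts trivially. Let $\psi$ be the sum of the translates of $r$ over the $k$ cosets. Then $\psi$ is equivariant, and $\psi|_Z$ is multiplication by $k$. So $F=\ker\psi$ is normal in $\tilde A$ and $F\cap Z=1$. Moreover, $FZ=\psi^{-1}(kZ)$ has index at most $k^{\operatorname{rank}Z}$ in $\tilde N$. ∎

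Put $\bar Y=\mathcal T/F$. Let $q$ be a constant bounding both $[\tilde A:FK]$ and the number of vertices of $\bar Y$. The graph $\bar Y$ may have infinitely many edges.

For $g\in\tilde A$, let $p_g$ be the image in $\bar Y$ of the segment $[\tilde y_0,g\tilde y_0]$. Let $|g|$ be its length, and let $\bar g$ be the class of $g$ in $\tilde A/FK$. Then
$$p_{gh}\simeq p_g\cdot\bar g\,p_h.\tag{4}$$
Since $F$ acts freely, $g'\mapsto p_{g'}$ is a bijection from $Fg$ onto the set of reduced paths with the same endpoints as $p_g$.

A path in $\bar Y$ is called a $\lambda$-path if its lifts to $\mathcal T$ project to $\lambda$-paths in $Y$. Let $\delta_Y$ be a hyperbolicity constant of $Y$, and let $\kappa$ be the bound in (H1) for $\lambda$-paths. Put $\lambda_1=2\lambda+6\kappa+4\delta_Y$.

Suppose $\lambda$-paths from $\alpha$ to $z$ and from $z$ to $\beta$ satisfy $(\alpha|\beta)_z\le\kappa+2\delta_Y$. Then their concatenation is a $\lambda_1$-path. Indeed, for $x$ on the first and $y$ on the second, the triangle inequality gives
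$$d(x,y)\ge d(x,z)+d(z,y)-2(\alpha|\beta)_z-4\kappa.$$

**Lemma 3.3.** *Let $\ell\ge1$, and let $p$ be a path in $\bar Y$ of length $k>(2q+2)\ell$. There is a path $p^*$ of length between $2\ell$ and $(2q+2)\ell$, made of edges of $p$, with the same first $\ell$ and the same last $\ell$ edges. If $p$ is a $\lambda$-path, then all subpaths of $p^*$ of length $\le\ell$ are $\lambda_1$-paths.*

*Proof.* Let $v_0,\dots,v_k$ be the vertices of $p$, and write $p[i,j]$ for its subpaths. Fix a lift to $\mathcal T$ of each vertex of $\bar Y$. For $\ell\le i\le k-\ell$, lift $p[i-\ell,i+\ell]$ through the chosen lift of $v_i$ and project it to $Y$. Let $\alpha_i,z_i,\beta_i$ be the initial, middle and final vertices of the result.

Call a pair $i\le j$ in $[\ell,k-\ell]$ *admissible* if $v_i=v_j$ and $(\alpha_i|\beta_j)_{z_i}\le\kappa+2\delta_Y$. If $p$ is not a $\lambda$-path, drop the second condition. All pairs $(i,i)$ are admissible.

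Start with $i_1=\ell$. Let $j_s$ be the largest index such that $(i_s,j_s)$ is admissible. Stop if $j_s>k-2\ell$, and otherwise put $i_{s+1}=j_s+\ell$. If the process stops at step $r$, put
$$p^*=p[0,i_1]\;p[j_1,i_2]\cdots p[j_{r-1},i_r]\;p[j_r,k].$$
Every piece has length $\ge\ell$. So the last assertion follows from admissibility.

It remains to show $r\le2q$. Suppose that three indices $a<b<c$ among the $i_s$ have $v_a=v_b=v_c$. By maximality of the $j_s$, the pairs $(a,b)$, $(a,c)$ and $(b,c)$ are not admissible. Hence $p$ is a $\lambda$-path, and with products based at $z_a=z_b=z_c$ we get
$$(\alpha_b|\beta_b)\ge\min\{(\alpha_b|\beta_c),(\beta_c|\alpha_a),(\alpha_a|\beta_b)\}-2\delta_Y>\kappa.$$
This contradicts the choice of $\kappa$. ∎

*Proof of Proposition 3.1 for positive level.* In this proof "controlled" means bounded in terms of $\nu$ and $R$.

*Step 1. Lifting the relations.* Apply Proposition 2.1(b) to the image of $E$ in $\hat G$. Lift each $a\in E$ to the element $\tilde a\in\tilde A$ for which $[\tilde y_0,\tilde a\tilde y_0]$ projects to $\gamma_a$.

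If $a,b$ and $c=ab$ lie in $E$, then the deck transformation $\tilde a\tilde b\tilde c^{-1}$ moves some vertex a controlled distance. Every vertex is within $q$ of $\tilde A\tilde y_0$. Hence
$$\tilde a\tilde b=l\,s\,l^{-1}\tilde c,\qquad l\in\tilde A,\quad s\in\Pi,\quad|s|\text{ controlled}.\tag{5}$$
Let $\tilde E$ consist of all the elements $\tilde a,l,s$. It has at most $\nu+2\nu^2$ elements.

Let $\ell_0,\lambda_2$ be given by (H2) for $\lambda_1$-paths in $Y$. By Proposition 2.1, we can choose a controlled $\ell\ge\ell_0$ such that:

- $|s|<\ell$ in every relation (5);
- $|\tilde a|<\ell$ for every $a\in E$ with $\|a\|\le R$;
- for $a\in A$, the inequality $d_Y(y_0,ay_0)\ge\ell/\lambda_2-\lambda_2$ implies $\|a\|>R$.

*Step 2. A finite graph.* Let $\Gamma=\langle\tilde E\rangle$, $\Gamma_0=\Gamma\cap FK$, and $\Phi=\Gamma/\Gamma_0$. Thus $|\Phi|\le q$. Let $\mathcal T_1$ be the subtree formed by the $\Gamma$-translates of the segments $[\tilde y_0,g\tilde y_0]$, $g\in\tilde E$.

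The graph $\Theta=\mathcal T_1/\Gamma_0$ is finite and connected. Its fundamental group is $\Gamma_0/(\Gamma_0\cap K)$, which has rank at most $q|\tilde E|$ by Schreier's lemma. There is a natural $\Phi$-equivariant map $\iota:\Theta\to\bar Y$. Each $p_g$ with $g\in\Gamma$ equals $\iota\omega_g$, where $\omega_g$ is the image of the same segment in $\Theta$. The paths $\omega_g$ also satisfy (4). So each relation (5) says that a product of six paths $\phi\omega_g^{\pm1}$ is null-homotopic in $\Theta$.

Mark the vertices of $\Theta$ of valence $\ge3$ and the $\Phi$-orbit of the base vertex. This orbit contains all vertices of valence $1$. The marked vertices cut $\Theta$ into a controlled number of segments. Cut each segment further at its middle vertex or its two middle vertices, and call the resulting pieces *arcs*.

The group $\Phi$ permutes the arcs. An arc of length $\ge2$ has exactly one marked end, so no element of $\Phi$ reverses it. Each $\omega_g$ is a concatenation of arcs.

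*Step 3. Shortening the arcs.* Choose a representative $e$ of each $\Phi$-orbit of arcs longer than $(2q+2)\ell$. Replace $e$ by a new arc, mapped to $\bar Y$ as the path $(\iota e)^*$ of Lemma 3.3. The stabilizer of $e$ fixes every edge of $\iota e$, and hence fixes $(\iota e)^*$. So the replacement extends equivariantly.

We obtain a $\Phi$-graph $\Theta^*$ of controlled size, equivariantly homeomorphic to $\Theta$, and an equivariant map $\iota^*:\Theta^*\to\bar Y$. The paths $\omega_g$ become reduced paths $\omega_g^*$ satisfying the same relations. Those shorter than $\ell$ are unchanged, and the others still have length $\ge\ell$.

For $a\in E$, every subpath of $\iota^*\omega^*_{\tilde a}$ of length $\le\ell$ is a $\lambda_1$-path. Indeed, if it lies within a new arc, then Lemma 3.3 applies. Otherwise it uses only the first or last $\ell$ edges of new arcs, and so it is a subpath of $p_{\tilde a}$.

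*Step 4. Solving in the free group.* Apply Lemma 1.6 to the paths $\omega_g^*$, $g\in\tilde E$. We get paths $\omega_g'$ of controlled length. Define $g'\in Fg$ by $p_{g'}\simeq\iota^*\omega_g'$. Let $f(a)$ be the image of $\tilde a'$ in $A$. Then (a) and (d) hold.

The word $\tilde a'\tilde b'(l's'l'^{-1}\tilde c')^{-1}$ lies in $F$. Its path is null-homotopic by (4) and Lemma 1.6(b), so the word equals $1$. Since $|s|<\ell$, we have $s'=s\in\Pi$. Projecting to $A$ gives (b).

If $|\tilde a|<\ell$, then $f(a)=a$. This covers all $a$ with $\|a\|\le R$. If $|\tilde a|\ge\ell$, then by Lemma 1.6(a) the path $\iota^*\omega'_{\tilde a}$ has length $\ge\ell$, and its subpaths of length $\le\ell$ are $\lambda_1$-paths. So it is a $\lambda_2$-path, and $\|f(a)\|>R$ by the choice of $\ell$. This proves (c). ∎

## §4. Descent through the levels: proof of Theorem 1

**Proposition 4.1.** *Let $0\le m\le\xi(S)$. Suppose that a system of length $\le\nu$ has a solution $(x_i)$ with $|x_i|_m\le\nu$. Then it has a solution $(x_i')$ with $|x_i'|_{m-1}$ bounded in terms of $\nu$, such that $x_i'$ and $x_i$ induce the same permutation of the marked points.*

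*Proof.* Write each $x_i$ as a word of length $\le\nu$ in the alphabet defining $|\cdot|_m$. Label each letter by the set it is taken from, which is $\Sigma$ or some $G_U$. A letter is a *top letter* if its $U$ has level exactly $m$. After substitution, the left side of each condition of the system is a word of length at most $L=\nu^2$. Put
$$R_0=6CL,\qquad R=5R_0.$$

*Step 1. Blocks.* Fix one of these words, $w=u_1\cdots u_k$, and put $p_i=u_1\cdots u_i$, $p_0=1$. A top letter $u_i\in G_U$ is called a *$W$-letter*, where $W=p_{i-1}U=p_iU$.

Let $W$ have level $m$. We claim that
$$d_W(p_{i-1},p_i)\le2C\quad\text{unless $u_i$ is a $W$-letter.}\tag{6}$$
For $u_i\in\Sigma$, this is Lemma 1.5(a). Otherwise $u_i\in G_{U'}$ and $V=p_iU'\ne W$. If $\partial V$ cuts $W$, use the inclusion $\partial V\subset p_{i-1}\mu\cap p_i\mu$. If not, use Lemma 1.5(c).

Among the domains having letters in $w$, say that $V$ is *older* than $W$ if the first $V$-letter precedes the first $W$-letter. Suppose that $V$ is older than $W$ and overlaps it. Applying (6) up to the first $V$-letter gives
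$$d_W(1,\partial V)\le2CL+C,\qquad d_W(1,p_i)\le2CL+2C\ \text{ for every $V$-letter }u_i.\tag{7}$$

Split the sequence of $W$-letters into *blocks*, by cutting it wherever a letter of an older overlapping domain intervenes. Let $\beta=\{i_1<\dots<i_r\}$ be a block of $W$, and let $U$ be the standard domain in the orbit of $W$. Put
$$c_s=p_{i_s}^{-1}p_{i_{s+1}-1},\qquad t_\beta=p_{i_1-1}^{-1}p_{i_r}=u_{i_1}c_1u_{i_2}\cdots c_{r-1}u_{i_r}.$$
These elements stabilize $U$. By (6) and (7),
$$\|c_s\|\le R_0,\qquad d_W(1,p_{i_1-1})\le R_0.\tag{8}$$

Call $\beta$ *long* if $\|t_\beta\|=d_W(p_{i_1-1},p_{i_r})>R$. If $\beta$ is followed by a letter of an older overlapping domain before any further $W$-letter, then $d_W(1,p_{i_r})\le R_0$, so $\beta$ is not long. Therefore a long block is the last block of its domain, and no letter of an older overlapping domain comes after it. For a long block, (6) and (8) give
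$$d_W(p_{i_r},w)\le R_0,\qquad d_W(1,w)>R-2R_0.\tag{9}$$
In particular, a word equal to $1$ has no long blocks.

*Step 2. The new letters.* For each standard $U$ of level $m$, form a set $E_U$ from all words of the system together. It consists of $1$, the top letters from $G_U$ and their inverses, the corresponding elements $c_s$, and all initial products of the expressions for the corresponding $t_\beta$. Its size is bounded in terms of $\nu$.

Let $f$ be given on each $E_U$ by Proposition 3.1 with the above $R$. Replace each top letter $u$ by $u'=f(u)\in G_U$, and keep all other letters. Since $f(u^{-1})=f(u)^{-1}$, this amounts to replacing the $x_i$ by new elements $x_i'$. The permutations of marked points do not change. By Proposition 3.1(d) and Lemma 1.5(d), $|x_i'|_{m-1}$ is bounded in terms of $\nu$.

It remains to show that each new word $w'$ is trivial if and only if $w$ is. Put $h_i=p_{i-1}u_i'p_i^{-1}$. Then
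$$w'=h_1\cdots h_k\,w.$$
Here $h_i\in G_W$ if $u_i$ is a $W$-letter, and $h_i=1$ if $u_i$ is not a top letter. By (8), we have $f(c_s)=c_s$. So, for every block,
$$h_\beta:=h_{i_1}\cdots h_{i_r}=p_{i_1-1}\,f(t_\beta)\,p_{i_r}^{-1}.$$
If $\beta$ is not long, then $h_\beta=1$. If $\beta$ is long, then $d_W(p_{i_1-1},h_\beta p_{i_r})=\|f(t_\beta)\|>R$. In this case (8) and (9) give
$$d_W(1,h_\beta w)>R-2R_0.\tag{10}$$

*Step 3. Collecting the factors.* We process the domains from the youngest to the oldest. For each block of the current domain $W$, we gather its factors $h_i$ into $h_\beta$, and we delete $h_\beta$ if the block is not long.

This is possible because every factor lying between two letters of the block commutes with $G_W$. Indeed, a factor from an older domain has domain disjoint from $W$, by the definition of blocks. A surviving factor from a younger domain comes from a long block. If that domain overlapped $W$, no $W$-letter could occur within or after that block.

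For the same reason, long blocks of overlapping domains occur in order of age. Therefore
$$w'=g_1\cdots g_n\,w,\qquad n\le L,$$
where the $g_j\in G_{V_j}$ are the elements $h_\beta$ of the long blocks, and $V_1,\dots,V_n$ are distinct and listed from the oldest. If $n=0$, then $w'=w$. This proves that all equations are preserved.

*Step 4. Inequations.* Suppose $n\ge1$. We show that $w'\ne1$. Put $w_j=g_j\cdots g_nw$ and $w_{n+1}=w$. We prove by downward induction on $j$ that
$$d_{V_i}(w,w_j)\le(n+3-j)C\qquad\text{for }i<j\le n+1.\tag{11}$$
The case $j=n+1$ is Lemma 1.5(a). Assume (11) for $j+1$. Then $d_{V_j}(g_jw,w_j)=d_{V_j}(w,w_{j+1})\le R_0$, and (10) gives
$$d_{V_j}(1,w_j)>R-3R_0.\tag{12}$$

Let $i<j$. If $V_i$ and $V_j$ are disjoint, then (11) follows from Lemma 1.5(c) and the induction hypothesis. If they overlap, then $d_{V_j}(1,\partial V_i)\le R_0$ by (7). By (9) and (12), both $d_{V_j}(w,\partial V_i)$ and $d_{V_j}(w_j,\partial V_i)$ exceed $C$. By Lemma 1.5(b), both $w$ and $w_j$ are within $C$ of $\partial V_j$ in $\mathcal C(V_i)$. So $d_{V_i}(w,w_j)\le2C$, and (11) holds.

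Finally, (12) with $j=1$ gives $d_{V_1}(1,w')>C$. Hence $w'\ne1$. ∎

**Corollary 4.2.** *If a system of length $\le\nu$ has a solution, then it has one whose word lengths are bounded in terms of $\nu$ and which induces the same permutations of the marked points.*

*Proof.* The length $|\cdot|_{\xi(S)}$ is bounded on $G$. Apply Proposition 4.1 for $m=\xi(S),\dots,0$, increasing $\nu$ at each step. ∎

*Proof of Theorem 1.* The word problem in mapping class groups is decidable, uniformly in $S$, by the Alexander method [12]. So Corollary 4.2 settles closed surfaces with $\xi\ge1$. A sphere with at most three marked points has a finite mapping class group. The torus has the same group as the torus with one marked point.

Let $S_0$ have non-empty boundary. Glue a disc with five marked points to each boundary circle, obtaining a closed surface $S$. The homomorphism $\mathrm{Mod}(S_0)\to\mathrm{Mod}(S)$ is injective [12; §3.6]. In each added disc, join the five points by a chain of four arcs.

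The image of $\mathrm{Mod}(S_0)$ is the centralizer of the half-twists about these arcs. Indeed, a class commuting with all of them preserves each arc up to isotopy, and hence fixes each endpoint. By the Alexander method, it has a representative which is the identity on the chains, and then on the added discs. The reverse inclusion is clear.

Thus a system over $\mathrm{Mod}(S_0)$ is equivalent to a system over $\mathrm{Mod}(S)$ in which every unknown is also required to commute with these half-twists. ∎

## §5. Class products: proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* (a). The inclusion $X\in c_1^G\cdots c_k^G$ means that the equation
$$X=z_1^{-1}c_1z_1\cdots z_k^{-1}c_kz_k$$
has a solution, so Theorem 1 applies. The Artin group of type $B_n$ is the subgroup of $\mathrm{Br}_{n+1}$ fixing one marked point [7]. For this group, apply Theorem 1 to each choice of permutations of the $z_i$ fixing that point.

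(b). If $e(X)<0$, then $X$ is not quasipositive. Otherwise apply (a) with $k=e(X)$ and all $c_i=\sigma_1$. ∎

*Proof of Corollary 3.* (a). By [14; Corollary 1.5], one can compute from a link a finite list of braids such that the link is quasipositive if and only if one of these braids is. Apply Theorem 2(b) to each of them.

(b). By Wendl's theorem [32], the contact structure of a planar open book is Stein fillable if and only if the monodromy $X$ is a product of positive Dehn twists. We bound the number of twists as in [24].

View the page as a disc with holes. Filling all holes but one gives a homomorphism from its mapping class group to that of an annulus, which is $\mathbb Z$. Let $\chi$ be the sum of these homomorphisms over all holes. Every non-trivial positive twist has $\chi\ge1$, so a positive factorization of $X$ has at most $\chi(X)$ factors. Positive twists fall into finitely many conjugacy classes, determined by the sets of holes enclosed. It remains to apply Theorem 2(a) finitely many times. ∎
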